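\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}
\usepackage[hmargin=1.15in,vmargin=1.3in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{df}{Definition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{hyp}{Hypothesis}[section]
\theoremstyle{remark}
\newtheorem{ex}{Example}[section]
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\tG}{\widetilde{G}}
\newcommand{\tE}{\widetilde{E}}
\newcommand{\tK}{\widetilde{K}}
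\newcommand{\tD}{\widetilde{D}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fu}{\mathfrak{u}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\res}{res}

\title{Motivic relations for endoscopic transfer and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\pi$ be a cuspidal representation of a unitary group of any dimension and any signature over a CM field, with base change $\Pi_1\boxplus\cdots\boxplus\Pi_g$. The Galois representation which $\pi$ defines in the cohomology of the Shimura variety should split into tensor products of exterior powers, with one factor for each $\Pi_i$ and each real place. Hecke operators detect this splitting only modulo $2$. For regular weight and very regular $\Pi_i$, we prove that the corresponding decomposition of the cohomology is cut out by motivated cycles, hence by absolute Hodge cycles. As a corollary, if the $\Pi_i$ are Hecke characters then the Hodge structure has complex multiplication and satisfies the Mumford--Tate conjecture. The cycles come from Chern classes acting on the residual cohomology of a larger Shimura variety.
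\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Periods of automorphic forms are expected to respect Langlands functoriality. Harris attached periods to conjugate self-dual representations in \cite{Har97}. In \cite{Lin15a}, Lin proposed that they are functorial for automorphic induction, base change and endoscopic transfer, and proved this for cyclic inductions of Hecke characters. Many further relations, with applications to Deligne's conjecture, have been found since; see \cite{Lin15b,Che22,GHL25}.

The periods of Harris are Petersson norms, so they record only a small part of a period matrix. Behind the relations among them lies the Tate conjecture, which says that a decomposition of Galois representations comes from a decomposition of motives. Such a decomposition constrains the whole period matrix. In this article we construct the decomposition of motives predicted by endoscopy, for unitary Shimura varieties of all dimensions and signatures.

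\bigskip

Let $F$ be a CM field with maximal real subfield $F^+$. Let $V$ be a hermitian space of dimension $n$ over $F$, of signature $(p_v,q_v)$ at the real place $v$. Let $\pi$ be a cohomological cuspidal representation of $U(V)$ of regular weight, and $M(\pi)$ its motive in the middle cohomology of the Shimura variety. The discrete series are indexed by families $I=(I_v)$ of subsets $I_v\subset\{1,\dots,n\}$ with $|I_v|=q_v$. Harmonic analysis gives a transcendental decomposition
$$M(\pi)_B\otimes\C=\bigoplus_I M_I .$$
Write the base change of $\pi$ as $\Pi_1\boxplus\cdots\boxplus\Pi_g$, with $\Pi_i$ cuspidal. The infinity types of the $\Pi_i$ define partitions $\{1,\dots,n\}=\bigsqcup_i A_{i,v}$. The conjecture of Langlands and Kottwitz \cite{Kot90} predicts that, up to a twist, the $\ell$-adic realization of $M(\pi)$ is a sum of representations
$$r_\bk=\bigotimes_{i,v}{\textstyle\bigwedge^{k_{i,v}}}r_{i,v},\qquad \bk=(k_{i,v}),\quad \sum_i k_{i,v}=q_v .$$
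Here $r_{i,v}$ is the suitably normalized Galois representation of $\Pi_i$, transported by the embedding $v$. The finite part $\pi_f$ determines the parities of the sums $\sum_v k_{i,v}$ and nothing more. So Hecke correspondences do not separate these summands in general.

We prove the following (Theorem \ref{decomposition}). \emph{Assume that each $\Pi_i$ is very regular. Then there is a decomposition}
$$M(\pi)=\bigoplus_\bk M(\pi)_\bk$$
\emph{in Andr\'e's category of motives, in which $M(\pi)_{\bk,B}\otimes\C$ is the sum of the $M_I$ with $|I_v\cap A_{i,v}|=k_{i,v}$ for all $i$ and $v$.} In particular the projectors are rational, with algebraic coefficients, in Betti and in de Rham cohomology, and they commute with an open subgroup of the Galois group.

``Very regular'' has the same meaning as in \cite{Lin15a}, and is an empty condition for a character. We impose no condition at the finite places and no non-vanishing of central $L$-values. The Shimura variety need not be compact.

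\bigskip

Here is the method. Fix a constituent $\Sigma=\Pi_i$ of rank $m$ and add $m$ hyperbolic planes to $V$. Our Shimura variety is a boundary stratum of the Shimura variety $X$ of the new space. Because $\Sigma$ occurs in the base change of $\pi$, the Eisenstein series induced from $\Sigma|\cdot|^s\otimes\pi$ has a pole at $s=1$. Its residues carry $M(\pi)$ into the cohomology of $X$, below the middle degree.

Chern classes act by zero on $M(\pi)$, but they do not act by zero on these residual classes. For the residue coming from $M_I$, their action is computed on a product of projective planes inside a product of Grassmannians. There is one plane for each $j\in A_{i,v}$. It is a plane of lines if $j\notin I_v$ and a plane of hyperplanes if $j\in I_v$. The first Chern class does not distinguish the two kinds, whereas the second Chern character has opposite signs on them. The ratio of two intersection pairings on $X$ therefore counts the elements of $I_v\cap A_{i,v}$. Both pairings are motivic, and restriction to the boundary brings the resulting operator back to $M(\pi)$.

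\bigskip

For Picard modular surfaces the parities already separate the summands, and the Tate classes were determined by Blasius and Rogawski \cite{BR92}. The case $n=2$ concerns Hilbert modular forms with complex multiplication. On surfaces, the corresponding Hodge classes were obtained from period relations by Murty and Ramakrishnan \cite{MR87}. The closest work in method is that of Ichino and Prasanna \cite{IP23} on the Jacquet--Langlands correspondence, and that of Sweeting \cite{Swe22} on Yoshida lifts. The idea of using a non-tempered representation of a larger group is theirs. They restrict a Hodge class to a subvariety, while we restrict an operator to a boundary stratum. The behaviour of residual classes at the boundary and in low degree is due to Rohlfs and Speh \cite{RS11} and to Grobner \cite{Gro13}; we reprove the cases that we need. The action of the cohomology of the compact dual was exploited by Venkataramana \cite{Ven01}. That the decomposition should hold one real place at a time is in the spirit of the plectic conjectures \cite{NS16}.

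Section \ref{applications} contains the applications. If all the $\Pi_i$ are Hecke characters, then $M(\pi)$ is a sum of motives of rank one. Its Hodge structure is then of CM type, and Tate classes and Hodge classes agree in all its tensor powers. For general $\Pi_i$, every Tate class in $M(\pi)$ is a combination of Hodge classes, provided that the Galois representation has the predicted shape and the $r_\bk$ are irreducible. We do not prove that our cycles are algebraic. This and the other remaining questions are listed at the end.

\section{Motives of unitary Shimura varieties}

\subsection{Notation}

We regard $\Qb$ as a subfield of $\C$. Put $d=[F^+:\Q]$. We fix a CM type of $F$ and identify it with the set of real places $v$ of $F^+$. Let $V$ be as in the introduction, and put
$$G=\Res_{F^+/\Q}U(V),\qquad D=\sum_v p_vq_v .$$
We assume $D>0$, since otherwise there is nothing to decompose. Let $\cD$ be the symmetric domain of $G$. For a neat compact open subgroup $K\subset G(\A_f)$, the Shimura variety
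$$S=G(\Q)\backslash \cD\times G(\A_f)/K$$
is smooth and quasi-projective of dimension $D$. We consider it over $\Qb$.

Let $E$ be an irreducible algebraic representation of $G$ over $\Qb$. We use the same letter for the local system on $S$. The infinitesimal character of $E^\vee$ at $v$ is a sequence $a_{v,1}>\cdots>a_{v,n}$ in $\Z+\frac{n-1}{2}$. We assume throughout:

\begin{hyp}\label{regular}
$E$ is \textbf{regular}: $a_{v,j}-a_{v,j+1}\geq 2$ for all $v$ and $j$.
\end{hyp}

For $I=(I_v)$ with $|I_v|=q_v$, let $\pi_I$ be the discrete series of $G(\R)$ whose Harish-Chandra parameter has the entries $a_{v,j}$, $j\in I_v$, on the factor $U(q_v)$, and the other entries on $U(p_v)$. By Hypothesis \ref{regular} and \cite{VZ84}, the $\pi_I$ are the only irreducible unitary representations which have cohomology with coefficients in $E$. For each of them this cohomology is a line in degree $D$.

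\subsection{Motives}

A \textbf{motive} means a Nori motive over $\Qb$ with coefficients in $\Qb$. We need mixed motives only in the proofs. The following facts will be used.

\begin{enumerate}
\item Motives form a Tannakian category, and the Betti realization $M\mapsto M_B$ is a fibre functor \cite{HM17}.
\item Over quasi-projective varieties there are derived categories of Nori motives. They have the six operations and a constructible $t$-structure, compatibly with the Betti realization \cite{IM24,Ter24,Tub23}. Hence cohomology with or without compact supports, pull-backs, cup products, Poincar\'e duality and Leray spectral sequences exist in the category of motives. The same holds for multiplication by the Chern classes of an algebraic vector bundle.
\item Pure Nori motives are equivalent to Andr\'e's motives (\cite{Ara13}, \cite[Chapter 10]{HM17}). So morphisms of pure motives are motivated cycles. Motivated cycles are absolute Hodge cycles \cite{And96}.
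\end{enumerate}

We often write $M$ for $M_B$, and $M_\C$ for $M_B\otimes_{\Qb}\C$. A subspace or a linear map is \textbf{motivic} if it is the realization of a subobject or of a morphism. A $\C$-linear map is called motivic if it is the complexification of a motivic map. Kernels, images and inverse images preserve this property. A linear map with motivic graph is motivic.

The local system $E$ underlies a pure motive on $S$. Indeed, fix an abelian variety $A_0$ with complex multiplication by $F$ of the chosen type. Then $S$ carries an abelian scheme $A$ with $F$-action, such that $\Hom_F(h_1(A_0),h_1(A))$ realizes $V$ (cf. \cite[\S3]{RSZ20}). The system $E$ is a direct factor of a tensor construction on $V\otimes\Qb$. Hecke correspondences lift to quasi-isogenies of $A$, so they act motivically.

\subsection{The motive of an automorphic representation}

The interior cohomology $H^D_!(S,E)$ is the image of $H^D_c(S,E)$ in $H^D(S,E)$. It is a pure motive. It contains the cuspidal cohomology, and its classes are represented by square-integrable harmonic forms. A discrete automorphic representation which is tempered at infinity is cuspidal \cite{Wal84}. Thus the interior cohomology equals the cuspidal cohomology, and
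\begin{equation}\label{types}
H^D_!(S,E)_\C=\bigoplus_I H^D_!(S,E)_I ,
\end{equation}
where the summand of index $I$ comes from the cusp forms of archimedean type $\pi_I$.

Let $\pi$ be a cuspidal representation of $G(\A)$ such that $\pi_\infty$ is one of the $\pi_I$. We choose a model of $\pi_f$ over $\Qb$, and a level with $\pi_f^K\neq0$.

\begin{df}
The motive of $\pi$ is the multiplicity space for the Hecke algebra
$$M(\pi)=\Hom\bigl(\pi_f^K,H^D_!(S,E)\bigr).$$
\end{df}

It is pure and does not change when $K$ shrinks. From (\ref{types}) we get $M(\pi)_\C=\bigoplus_I M_I$. The dimension of $M_I$ is the cuspidal multiplicity of $\pi_I\otimes\pi_f$.

\section{Base change}

\subsection{Counting operators}

We also assume throughout:

\begin{hyp}\label{basechange}
There are conjugate self-dual unitary cuspidal representations $\Pi_i$ of $GL_{n_i}(\A_F)$, $1\leq i\leq g$, such that $\Pi=\Pi_1\boxplus\cdots\boxplus\Pi_g$ is the base change of $\pi$ at almost all places, and $\Pi$ has infinity type $\bigl((z/\bar z)^{a_{v,j}}\bigr)_{1\leq j\leq n}$ at each $v$.
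\end{hyp}

This hypothesis mainly fixes notation. In regular weight it follows from the base change theorems; see \cite{Lab11} and \cite[\S1.3.3]{GHL25}. The $\Pi_i$ are tempered everywhere \cite{Car12}.

Let $A_{i,v}$ be the set of $j$ such that $(z/\bar z)^{a_{v,j}}$ occurs in the infinity type of $\Pi_i$ at $v$. These sets partition $\{1,\dots,n\}$. In particular the $\Pi_i$ are pairwise distinct.

\begin{df}
The constituent $\Pi_i$ is \textbf{very regular} if $|a_{v,j}-a_{v,j'}|\geq3$ for all $v$ and all $j\neq j'$ in $A_{i,v}$.
\end{df}

\begin{df}
The \textbf{counting operator} $N_{i,v}$ is the endomorphism of $H^D_!(S,E)_\C$, or of $M(\pi)_\C$, which acts on the summand of index $I$ by the integer $|I_v\cap A_{i,v}|$.
\end{df}

Our aim is to show that $N_{i,v}$ is motivic on $M(\pi)$.

\subsection{The multiplicity formula}

The endoscopic classification \cite{Mok15,KMSW} gives the following in our situation.

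\begin{thm}\label{multiplicity}
There are $\delta_1,\dots,\delta_g\in\Z/2\Z$, depending on $\pi_f$ but not on $I$, with the following property. If $\sum_v|I_v\cap A_{i,v}|\equiv\delta_i \pmod 2$ for all $i$, then $\dim M_I=1$. Otherwise $M_I=0$.
\end{thm}

The classification still depends on the twisted weighted fundamental lemma, so we record where it enters. We use Theorem \ref{multiplicity} for the case $n_i=d=1$ of Theorem \ref{main}, and to compute the ranks of the summands $M(\pi)_\bk$. Corollary \ref{CM} relies on these ranks. The construction of the cycles does not use it.

\section{Residual representations}

\subsection{The larger unitary group}

We fix a very regular constituent $\Sigma=\Pi_i$, and put
$$m=n_i,\qquad A_v=A_{i,v},\qquad e=md .$$
Let $\tG$ be the restriction to $\Q$ of the unitary group of the sum of $V$ and $m$ hyperbolic planes. It has a maximal parabolic subgroup $P=(G'\times G)U$, where $G'=\Res_{F/\Q}GL_m$ and $U$ is the unipotent radical. Let $X$ be the Shimura variety of $\tG$ at a neat level $\tK$, and $\widetilde{\cD}$ its symmetric domain. We put
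$$\tD=\dim X=D+d(mn+m^2),\qquad R=\tD-2e .$$

For each $v$, consider the $n+2m$ numbers
$$a_{v,j}\quad(1\leq j\leq n),\qquad a_{v,j}\pm1\quad(j\in A_v).$$
They are distinct by our regularity assumptions. So they form the infinitesimal character of $\tE^\vee$, for an irreducible algebraic representation $\tE$ of $\tG$. Let $\widetilde{\mathfrak g}=\widetilde{\mathfrak k}\oplus\fp$ be the complexified Cartan decomposition. For a $(\widetilde{\mathfrak g},\tK_\infty)$-module $\mathcal M$ we abbreviate
$$H^j(\mathcal M)=H^j(\widetilde{\mathfrak g},\tK_\infty;\mathcal M\otimes\tE).$$

\subsection{Archimedean components}

With normalized induction from $P(\R)$, put
$$\cI_I(s)=\Ind(\Sigma_\infty|\det|^s\otimes\pi_I).$$
We write $\cI_I(s)[\log]$ when the inducing representation is also tensored with the polynomials in $\log|\det|$. Let $J_I$ be the Langlands quotient of $\cI_I(1)$. Since $\Sigma$ is conjugate self-dual, $J_I$ is the image of the convergent intertwining operator $\cI_I(1)\to\cI_I(-1)$. It is the only irreducible submodule of $\cI_I(-1)$. The $J_I$ are pairwise non-isomorphic.

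Consider the subgroup $L_I=\prod_v\prod_{j=1}^nL_{v,j}$ of $\tG(\R)$ given by
$$
L_{v,j}=\begin{cases}
U(2,1)& j\in A_v,\ j\notin I_v,\\
U(1,2)& j\in A_v,\ j\in I_v,\\
U(1,0)& j\notin A_v,\ j\notin I_v,\\
U(0,1)& j\notin A_v,\ j\in I_v.
\end{cases}
$$
Ordering the blocks by $j$ defines a $\theta$-stable parabolic subalgebra $\mathfrak q=\mathfrak l\oplus\fu$ with Levi subgroup $L_I$. We have $\dim(\fu\cap\fp)=R$. Each block of size three carries three consecutive entries of the infinitesimal character. Hence the highest weight $\lambda$ of $\tE^\vee$ is a character of $L_I$.

The trivial representation of $U(2,1)$ is the Langlands quotient of the principal series induced from the character $|\cdot|_\C\otimes1$ of $\C^\times\times U(1,0)$. The same holds for $U(1,2)$ and $\C^\times\times U(0,1)$. Cohomological induction carries the corresponding principal series of $L_I$, twisted by $\lambda$, to a standard module of $\tG(\R)$, whose Langlands quotient is $A_{\mathfrak q}(\lambda)$ (\cite[Theorem 6.16]{VZ84}, \cite[Chapter XI]{KV95}). The inducing data are the characters $(z/\bar z)^{a_{v,j}}|z|_\C$, $j\in A_v$, and the discrete series in which $a_{v,j}$ lies on a negative line exactly when $j\in I_v$. So this standard module is $\cI_I(1)$, and
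\begin{equation}\label{Aq}
J_I\cong A_{\mathfrak q}(\lambda).
\end{equation}

\begin{lem}\label{injective}
The space $H^R(J_I)$ is a line, and it injects into $H^R(\cI_I(-1)[\log])$.
\end{lem}

\begin{proof}
The first statement follows from (\ref{Aq}) and \cite[Theorem 5.5]{VZ84}. For the second, it suffices to show that $\cI_I(-1)[\log]$ has no cochains of degree $R-1$.

Let $x$ be a central element of $\mathfrak l$ on which the roots of $\fu$ are positive. The $\tK_\infty$-types of $\cI_I(-1)[\log]$ are those of $\cI_I(1)$. This module is cohomologically induced from a module on which $x$ acts by $\lambda(x)$. By the generalized Blattner formula \cite[Chapter V]{KV95}, the highest weight $\mu$ of any such type satisfies
$$\mu(x)\geq\bigl(\lambda+2\rho(\fu\cap\fp)\bigr)(x).$$
Since $\dim(\fu\cap\fp)=R$, every weight of $\bigwedge^{R-1}\fp\otimes\tE^\vee$ takes a strictly smaller value on $x$.
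\end{proof}

\begin{lem}\label{degrees}
Put $b=dm(m-1)/2$. The cohomology of $\cI_I(-1)[\log]$ starts in degree $R$. In that degree it is the tensor product of the cohomology of $\Sigma_\infty$ in degree $b$ and that of $\pi_I$ in degree $D$, hence a line. The cohomology of $\cI_I(1)[\log]$ starts in degree $R+3e$.
\end{lem}

\begin{proof}
We use \cite[Theorem III.3.3]{BW00}. For $s=\pm1$, a single Kostant constituent of $H^*(\mathrm{Lie}\,U,\tE)$ contributes. Its degree $\ell(s)$ is the number of roots of $U$ which are positive on the infinitesimal character of the inducing representation. The cohomology of $\Sigma_\infty$ starts with a line in degree $b$ \cite[Lemme 3.14]{Clo90}. So the first non-zero degree is $\ell(s)+b+D$.

Fix $v$. Let $a,a'$ run over the $a_{v,j}$ with $j\in A_v$, and let $c$ run over all the $a_{v,j}$. The roots of $U$ take the values
$$a+s-c,\qquad c-a+s,\qquad a-a'+2s .$$
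If $c\neq a$, exactly one of the first two is positive. If $a\neq a'$, the third is positive exactly when $a>a'$. The remaining $3m$ roots, for which $c=a$ or $a'=a$, have the sign of $s$. Therefore
$$\ell(-1)=dm(n-1)+b,\qquad \ell(1)=\ell(-1)+3e .$$
Finally $\ell(-1)+b+D=D+d(mn+m^2)-2e=R$.
\end{proof}

\subsection{Eisenstein series}

Let $\cA$ be the space of automorphic forms on $\tG$ with the generalized infinitesimal character of $\tE^\vee$. Franke's theorem \cite{Fra98} gives $H^j(X,\tE)_\C=H^j(\cA)^{\tK}$.

Let $\mathcal V$ be the sum of all cuspidal representations $\pi'$ of $G(\A)$ whose archimedean component is one of the $\pi_I$. The decomposition by cuspidal support (\cite[III.3]{MW95}, \cite{FS98}) gives
$$\cA=\cA_\Sigma\oplus\cA^\Sigma .$$
Here $\cA_\Sigma$ collects the supports $\Sigma|\det|\otimes\pi'$ with $\pi'\subset\mathcal V$, and $\cA^\Sigma$ collects all the others. We write $H^j_\Sigma=H^j(\cA_\Sigma)^{\tK}$, and $x_\Sigma$ for the component of a class $x$ in $H^j_\Sigma$. Let $\cA^2_\Sigma$ be the square-integrable part of $\cA_\Sigma$.

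\begin{prop}\label{lowdegree}
The module $\cA^2_\Sigma$ is a direct sum of irreducible representations whose archimedean components are among the $J_I$. The map $H^j(\cA^2_\Sigma)\to H^j(\cA_\Sigma)$ is bijective for $j\leq\tD$.
\end{prop}

\begin{proof}
A form in $\cA_\Sigma$ is determined by its constant term along $P$. This constant term lies in $Q(1)\oplus Q(-1)$, where
$$Q(s)=\Ind_{P(\A)}^{\tG(\A)}\bigl(\Sigma|\det|^s\otimes\C[\log|\det|]\otimes\mathcal V\bigr).$$
By the criterion of Langlands \cite[I.4.11]{MW95}, the form is square-integrable if and only if its component in $Q(1)$ vanishes. Thus the semisimple module $\cA^2_\Sigma$ embeds in $Q(-1)$. Filtering by the degree in $\log|\det|$, we see that the archimedean component of each summand embeds in some $\cI_I(-1)$. This proves the first statement.

The Eisenstein series of a flat section $\varphi_s$ has constant term $\varphi_s+\mathcal M(s)\varphi_s$, where $\mathcal M(s)$ is the intertwining operator. Its Laurent coefficients at $s=1$ belong to $\cA_\Sigma$. Their components in $Q(1)$ are the Taylor coefficients of $\varphi_s$, and these span $Q(1)$. So we have an exact sequence
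$$0\to\cA^2_\Sigma\to\cA_\Sigma\to Q(1)\to0 .$$
By Lemma \ref{degrees}, $H^j(Q(1))=0$ for $j<R+3e=\tD+e$.
\end{proof}

The next lemma is the point where we use that $\Sigma$ is a constituent of $\Pi$.

\begin{lem}\label{pole}
There is a vector $\psi\in\Ind(\Sigma_f|\det|^{-1}\otimes\pi_f)$, with $\psi(1)\neq0$, which has the following property. Take any $I$ and any embedding of $\pi_I\otimes\pi_f$ in $\mathcal V$. Then the resulting subspace $J_I\otimes\psi$ of $Q(-1)$ consists of constant terms of forms in $\cA^2_\Sigma$.
\end{lem}

\begin{proof}
Choose the Weyl element which defines $\mathcal M(s)$ to act trivially on $V$. It then commutes with $G$. So on any copy of $\pi_I\otimes\pi_f$ we have $\mathcal M(s)=\mathcal M_\infty(s)\otimes\mathcal M_f(s)$, where $\mathcal M_f(s)$ depends only on $\Sigma$ and $\pi_f$. Outside a finite set $T$ of places, $\mathcal M_f(s)$ acts on the spherical vector by
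$$\frac{L^T(s,\Sigma\times\Pi^\vee)\,L^T(2s,\Sigma,\mathrm{As})}{L^T(s+1,\Sigma\times\Pi^\vee)\,L^T(2s+1,\Sigma,\mathrm{As})},$$
where $\mathrm{As}$ is one of the two Asai representations. By \cite{JS81,Sha81}, the function $L^T(s,\Sigma\times\Pi^\vee)$ has a simple pole at $s=1$. The three other factors are absolutely convergent Euler products there.

A local intertwining operator cannot vanish at $s=1$, as one sees on sections supported in the open Bruhat cell. On the other hand, the pole of $\mathcal M(s)$ at $s=1$ is at most simple \cite[IV.1.11]{MW95}. So the local operators are holomorphic at $s=1$, and $\mathcal M_f(s)$ has a simple pole.

Take $\psi\neq0$ in the image of its residue. After a right translation we have $\psi(1)\neq0$. Since $\mathcal M_\infty(1)$ has image $J_I$, the residues of the Eisenstein series have the required constant terms.
\end{proof}

\subsection{Restriction to the boundary}

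From now on $\tK$ is small enough to fix $\psi$. We also arrange that $K_P=\tK\cap P(\A_f)$ has the form $(K'\times K)K_U$. This holds for the principal congruence subgroups of a lattice adapted to the Levi decomposition. Put
$$\xi=\psi(1)\in\Sigma_f^{K'}\otimes\pi^K_{f,\C}.$$
Let $\fm$ be the maximal ideal defined by $\delta_P^{1/2}\Sigma_f|\det|^{-1}\otimes\pi_f$ in the spherical Hecke algebra of $G'\times G$, away from a large finite set of places. A subscript $\fm$ denotes the generalized eigenspace, for this algebra or for one of its two factors.

\begin{lem}\label{noeisenstein}
Every automorphic form on $G$ which has the generalized infinitesimal character of $E^\vee$ and belongs to the generalized eigenspace of $\fm$ is cuspidal. In particular $H^*(S,E)_\fm=H^D_!(S,E)_\fm$.
\end{lem}

\begin{proof}
A proper cuspidal support contains a factor $\tau|\det|^s$, with $\tau$ unitary cuspidal on a general linear group and $s$ real. By Clozel's purity lemma \cite[Lemme 4.9]{Clo90}, its infinity type consists of characters $z^\alpha\bar z^\beta$ with $\alpha+\beta=2s$. Both $\alpha$ and $-\beta$ occur in the infinitesimal character, at different positions. As the latter is regular, $s\neq0$.

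At an unramified split place, the Satake parameters of $\tau|\det|^s$ then cannot all have absolute value $1$. Those of $\pi$ do, because $\Pi$ is tempered.
\end{proof}

\begin{prop}\label{boundary}
There are a motivic local system $\cG$ on $S$, a submotive $B\subset H^D(S,\cG)$, and a morphism of motives $\res:H^R(X,\tE)\to B$, with the following properties.
\begin{enumerate}
\item The local system $\Sigma_f^{K'}\otimes E_\C$ is a direct factor of $\cG_\C$, and
$$B_\C=\Sigma_f^{K'}\otimes H^D_!(S,E)_{\fm,\C}.$$
In particular (\ref{types}) gives a decomposition $B_\C=\bigoplus_IB_I$.
\item We have $\res(x)=\res(x_\Sigma)$ for all $x$. The part of $H^R_\Sigma$ of archimedean type $J_I$ is sent into $B_I$.
\item The complexified image of $\res$ contains $M(\pi)_\C\otimes\xi$.
\end{enumerate}
\end{prop}

\begin{proof}
Consider the manifold
$$Y=P(\Q)\backslash\widetilde{\cD}\times P(\A_f)/K_P ,$$
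with its natural maps to $X$ and $\phi:Y\to S$. Let $j:X\to X^*$ be the minimal compactification. Let $\iota:Z\to X^*$ be the union of the boundary components of type $P$ which are indexed by $P(\A_f)$. Then $Z$ is a finite disjoint union of copies of $S$, and the projection $f:Z\to S$ is defined over $\Qb$ \cite{Pin90}. The complex
$$\mathcal F=f_*\iota^*Rj_*\tE$$
is motivic. Its Betti realization is $R\phi_*\tE$, and the motivic restriction map $H^*(X,\tE)\to H^*(S,\mathcal F)$ realizes the pull-back to $Y$ \cite{LR91,Pin92}. The group $P(\A_f)$ acts algebraically on the tower of the pairs $(X^*,Z)$. So the Hecke operators of $G'\times G$ on $H^*(Y,\tE)$ are motivic, and so is the projection onto the generalized eigenspace of $\fm$.

Let $Y'$ be the locally symmetric space of $G'$ at level $K'$. Write Kostant's decomposition as $H^*(\mathrm{Lie}\,U,\tE)=\bigoplus_w(E'_w\otimes E_w)[-\ell(w)]$. The complex $R\phi_*\tE$ splits accordingly. This gives a Hecke-equivariant decomposition which splits the Leray filtration:
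$$H^*(Y,\tE)=\bigoplus_w\bigl(H^*(Y',E'_w)\otimes H^*(S,E_w)\bigr)[-\ell(w)].$$
We localize at $\fm$. By Franke's theorem and \cite{JS81}, only the given twist of $\Sigma$ contributes to the first factor. Its infinitesimal character determines $w$. For this $w$ we have $\ell(w)=\ell(-1)$ and $E_w=E$. By Lemma \ref{noeisenstein}, the second factor is interior and concentrated in degree $D$. In total degree $R$, the first factor is therefore in its lowest degree $b$, where it equals $\Sigma_f^{K'}$.

Let $\cG$ be the cohomology sheaf of $\mathcal F$ in degree $R-D$. The Leray spectral sequence degenerates, and identifies $H^R(Y,\tE)_\fm$ with a submotive $B$ of $H^D(S,\cG)$. We define $\res$ as the pull-back to $Y$ followed by the projection onto $B$. This proves (1).

On automorphic forms, the pull-back to $Y$ is computed by taking the constant term along $P$ and evaluating at $1\in\tG(\A_f)$ \cite{Sch83}. After localization at $\fm$, only the component of the constant term in $Q(-1)$ contributes, by the previous paragraphs. This component vanishes on $\cA^\Sigma$. Moreover $J_I$ admits no non-zero map to $\cI_{I'}(-1)[\log]$ for $I'\neq I$. This proves (2).

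Finally, an element $y\neq0$ of $M_I$ corresponds to an embedding of $\pi_I\otimes\pi_f$ in $\mathcal V$. Lemma \ref{pole} gives a copy of $J_I$ in $\cA^2_\Sigma$ with constant terms $J_I\otimes\psi$. By Lemmas \ref{injective} and \ref{degrees}, the map $\res$ sends its class of degree $R$ to a non-zero multiple of $y\otimes\xi$. This proves (3).
\end{proof}

\section{Motivic relations for endoscopic transfer}

\subsection{Calculation of Chern numbers}

The factor of $\widetilde{\cD}$ at $v$ is the space of negative subspaces of dimension $q_v+m$. Let $\mathcal S_v$ be the algebraic vector bundle on $X$ which comes from the tautological bundle. Put
$$\eta=-\sum_v c_1(\mathcal S_v)\in H^2(X)(1),\qquad \theta_v=2\,\mathrm{ch}_2(\mathcal S_v)\in H^4(X)(2).$$
These classes are represented by invariant forms, that is, by elements of $(\bigwedge\fp^*)^{\tK_\infty}$. The same elements represent the corresponding classes of the tautological bundles on the compact dual, which is a product of Grassmannians. They act on $H^*(\mathcal M)$, functorially in $\mathcal M$.

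\begin{lem}\label{chern}
Let $0\neq x\in H^R(J_I)$. Then $\eta^{2e}x\neq0$, and
$$\theta_v\,\eta^{2e-2}x=t_v(I)\,\eta^{2e}x,\qquad\text{where }\ t_v(I)=\frac{m-2|I_v\cap A_v|}{e(2e-1)} .$$
\end{lem}

\begin{proof}
As $J_I$ is unitary, the differential on its cochains is zero. By (\ref{Aq}) and \cite[Theorem 5.5]{VZ84},
$$H^{R+j}(J_I)\cong\Bigl({\textstyle\bigwedge^j}(\mathfrak l\cap\fp)^*\Bigr)^{L_I\cap\tK_\infty}.$$
This isomorphism evaluates a cochain on $\bigwedge^j(\mathfrak l\cap\fp)\wedge\bigwedge^R(\fu\cap\fp)$ and on the highest weight vector of $\tE^\vee$. An invariant form has weight zero for the centre of $\mathfrak l$. Hence it vanishes on any family of vectors of $\mathfrak q\cap\fp$ which contains a vector of $\fu\cap\fp$. So it acts on the right hand side through its restriction to $\mathfrak l\cap\fp$.

The right hand side is the cohomology of the compact dual of $L_I$. This is a product of $e$ projective planes, with cohomology ring
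$$\C[\,h_{v,j}: j\in A_v\,]/(h_{v,j}^3).$$
Up to a scalar, the class $x$ corresponds to $1$. The restriction of $\mathcal S_v$ is the sum of a trivial bundle and one bundle for each $j\in A_v$.

For a block $U(2,1)$, that bundle is the tautological line in $\C^3$, with Chern character $\exp(-h_{v,j})$. For a block $U(1,2)$, it is the tautological plane, with Chern character $3-\exp(h_{v,j})$. Therefore
$$\eta=\sum_{v,j}h_{v,j},\qquad \theta_v=\sum_{j\in A_v\setminus I_v}h_{v,j}^2-\sum_{j\in A_v\cap I_v}h_{v,j}^2 .$$
The multinomial formula gives
$$\eta^{2e}=\frac{(2e)!}{2^e}\prod h^2,\qquad \theta_v\eta^{2e-2}=\bigl(m-2|I_v\cap A_v|\bigr)\frac{(2e-2)!}{2^{e-1}}\prod h^2 ,$$
where the products run over all $e$ generators.
\end{proof}

\subsection{The intersection pairing}

The identity of Lemma \ref{chern} lives in degree $\tD+2e$, where residual classes may vanish in the cohomology of $X$. We shall instead read it as an identity between intersection numbers in degree $\tD$.

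Everything above applies also to $(\Sigma^\vee,\pi^\vee,\tE^\vee)$. Objects attached to these dual data will carry a prime, as in ${H'}^j_\Sigma$. By Proposition \ref{lowdegree}, for $j\leq\tD$ we can identify $H^j_\Sigma$ and ${H'}^j_\Sigma$ with spaces of square-integrable harmonic forms. Let $\langle\,,\rangle$ be the motivic Poincar\'e pairing between $H^{\tD}_!(X,\tE)$ and $H^{\tD}_!(X,\tE^\vee)$.

\begin{lem}\label{pairing}
The spaces $H^{\tD}_\Sigma$ and ${H'}^{\tD}_\Sigma$ consist of interior classes. Let $z$ and $z'$ be interior classes of degree $\tD$, and assume that $z=z_\Sigma$ or $z'=z'_\Sigma$. Then
$$\langle z,z'\rangle=\int_Xz_\Sigma\wedge z'_\Sigma .$$
\end{lem}

\begin{proof}
Let $\cH$ and $\cH'$ be the spaces of square-integrable harmonic forms of degree $\tD$ with values in $\tE_\C$ and $\tE^\vee_\C$. They are finite-dimensional and are computed by the discrete spectrum \cite{BG83}. Integration puts them in perfect duality. They decompose by cuspidal support. Since distinct supports are orthogonal in $L^2$, the space $H^{\tD}_\Sigma\subset\cH$ pairs non-trivially only with ${H'}^{\tD}_\Sigma$.

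We recall a consequence of the de Rham--Kodaira decomposition. A closed form $\zeta$ with compact support is cohomologous to its harmonic projection $h(\zeta)$. Moreover $\zeta$ and $h(\zeta)$ have the same integrals against square-integrable harmonic forms.

Let $z\in H^{\tD}_\Sigma$. The map $\cH'\to H^{\tD}(X,\tE^\vee)_\C$ respects supports, and it is injective on ${H'}^{\tD}_\Sigma$. So the linear form $\int z\wedge(\cdot)$ vanishes on its kernel, and extends to $H^{\tD}(X,\tE^\vee)_\C$. By Poincar\'e duality it is given by a closed form $\zeta$ with compact support. Then $h(\zeta)=z$, so that $z$ is interior.

If $z'$ is the class of a closed form $\zeta'$ with compact support, we get
$$\langle z,z'\rangle=\int\zeta\wedge h(\zeta')=\int z\wedge h(\zeta')=\int z\wedge z'_\Sigma .$$
The other half of the lemma is symmetric.
\end{proof}

\subsection{The decomposition}

\begin{thm}\label{main}
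Assume Hypotheses \ref{regular} and \ref{basechange}. If $\Pi_i$ is very regular, then for every real place $v$ the counting operator $N_{i,v}$ is an endomorphism of the motive $M(\pi)$.
\end{thm}

\begin{proof}
We keep the notation $\Sigma=\Pi_i$, and write $N=N_{i,v}$. If $e=1$, there is a single real place, and $N$ takes only the values $0$ and $1$. It is then a scalar by Theorem \ref{multiplicity}. We now assume $e\geq2$.

\medskip
\emph{Step 1: a motivic relation on $X$.} Consider the submotives
\begin{align*}
W&=\{x\in H^R(X,\tE):\ \eta^ex\text{ and }\theta_v\eta^{e-2}x\text{ are interior}\},\\
W'&=\{x'\in H^R(X,\tE^\vee):\ \eta^ex'\text{ is interior}\},\\
\Gamma&=\{(x,y)\in W\oplus W:\ \langle\theta_v\eta^{e-2}x-\eta^ey,\ \eta^ex'\rangle=0\text{ for all }x'\in W'\}.
\end{align*}
Note that $\eta^e$ and $\theta_v\eta^{e-2}$ carry the same Tate twist, and that $R+2e=\tD$. By Lemma \ref{pairing}, $W_\C$ contains $H^R_\Sigma$ and $W'_\C$ contains ${H'}^R_\Sigma$.

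Let $\mathsf T$ be the endomorphism of $H^R_\Sigma$ which acts by $t_v(I)$ on the part of type $J_I$. Take $x,y\in W_\C$ and $x'\in W'_\C$. Suppose that $x$ and $y$ lie in $H^R_\Sigma$, or that $x'$ lies in ${H'}^R_\Sigma$. The identity of Lemma \ref{chern} holds for differential forms, since the cochains of $J_I$ equal their cohomology. With Lemma \ref{pairing} it gives
\begin{equation}\label{key}
\langle\theta_v\eta^{e-2}x-\eta^ey,\ \eta^ex'\rangle=\int_X\eta^{2e}\wedge(\mathsf Tx_\Sigma-y_\Sigma)\wedge x'_\Sigma .
\end{equation}
It follows that $(x,\mathsf Tx)\in\Gamma_\C$ for every $x\in H^R_\Sigma$.

Conversely, let $(x,y)\in\Gamma_\C$, and apply (\ref{key}) to all $x'\in{H'}^R_\Sigma$. The harmonic forms of degree $2\tD-R$ which come from $\cA^2_\Sigma$ are in perfect duality with ${H'}^R_\Sigma$. Hence $\eta^{2e}\wedge(\mathsf Tx_\Sigma-y_\Sigma)=0$. By Lemma \ref{chern} we conclude that $y_\Sigma=\mathsf Tx_\Sigma$.

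\medskip
\emph{Step 2: restriction to the boundary.} Let $B^0\subset B$ be the image of $\res$. Let $N$ act on $B_I$ by $|I_v\cap A_v|$. By Proposition \ref{boundary}(2), the space $B^0_\C=\res(H^R_\Sigma)$ is stable under $N$, and
$$\res\circ\mathsf T=\frac{m-2N}{e(2e-1)}\circ\res\qquad\text{on }H^R_\Sigma .$$
Step 1 now shows that the submotive $(\res\oplus\res)(\Gamma)$ of $B^0\oplus B^0$ has as complexification the graph of $(m-2N)/(e(2e-1))$. Therefore $N$ is motivic on $B^0$.

\medskip
\emph{Step 3: return to $M(\pi)$.} The space $C=H^0(S,\cG^\vee\otimes E)$ of maps of local systems $\cG\to E$ is a motive. Contraction is a morphism of motives
$$\kappa:B^0\otimes C\longrightarrow H^D(S,E).$$
By Borel's density theorem, $E$ is irreducible on each connected component of $S$. So the endomorphisms of $E$ are the locally constant functions, and they preserve each $H^D_!(S,E)_I$. By Proposition \ref{boundary}(1), contraction therefore sends $B_I\otimes C_\C$ into $H^D_!(S,E)_I$.

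Thus $\kappa$ intertwines $N\otimes1$ with $N$. Its image $H^0$ is a submotive of $H^D_!(S,E)$, and $N$ is motivic on $H^0$.

Choose a linear form on $\Sigma_f^{K'}$ whose contraction with $\xi$ is a non-zero vector $u\in\pi^K_{f,\C}$. By Proposition \ref{boundary}(1) this form extends to an element of $C_\C$. Proposition \ref{boundary}(3) then gives $M(\pi)_\C\otimes u\subset H^0_\C$. The set of all $u$ with this property is a subspace defined over $\Qb$, so we can take $u\neq0$ rational over $\Qb$. The map $y\mapsto y\otimes u$ embeds the motive $M(\pi)$ in $H^0$, and it commutes with $N$. Hence $N$ is motivic on $M(\pi)$.
\end{proof}

The counting operators commute with each other and are semisimple with integer eigenvalues. The projectors onto their joint eigenspaces are polynomials in them with rational coefficients. Since $M(\pi)$ is pure, we have proved:

\begin{thm}\label{decomposition}
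Assume Hypotheses \ref{regular} and \ref{basechange}, and assume that all the $\Pi_i$ are very regular. Then $M(\pi)=\bigoplus_\bk M(\pi)_\bk$ in Andr\'e's category of motives over $\Qb$ with coefficients in $\Qb$, where
$$M(\pi)_{\bk,\C}=\bigoplus_{I\,:\ |I_v\cap A_{i,v}|=k_{i,v}\ \forall i,v}M_I .$$
In particular the projectors are absolute Hodge cycles.
\end{thm}

By Theorem \ref{multiplicity}, the summand $M(\pi)_\bk$ vanishes unless $\sum_vk_{i,v}\equiv\delta_i$ for all $i$. In that case
\begin{equation}\label{rank}
\operatorname{rank}M(\pi)_\bk=\prod_{i,v}\binom{n_i}{k_{i,v}}=\dim r_\bk .
\end{equation}

\begin{ex}
Let $F$ be imaginary quadratic, let $V$ have signature $(2,2)$, and let $n_1=n_2=2$. The predicted Galois representations are $\det r_1$, $r_1\otimes r_2$ and $\det r_2$. Hecke operators isolate the middle one, but leave the two determinants together. Theorem \ref{decomposition} separates them.

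More generally, take signature $(n_1,n_2)$, and choose $\pi_f$ of the appropriate parity. The theorem splits off the line which corresponds to $\det r_2$ from a motive whose rank is about $\frac12\binom{n}{n_2}$.
\end{ex}

\section{Application: periods, Hodge classes and Tate classes}\label{applications}

We keep the assumptions of Theorem \ref{decomposition}. A \textbf{Tate class} is an $\ell$-adic class which is fixed by an open subgroup of the Galois group.

\subsection{Summands of rank one}

By (\ref{rank}), a non-zero summand $M(\pi)_\bk$ has rank one when every $k_{i,v}$ is $0$ or $n_i$. It then consists of a single line $M_I$, and Theorem \ref{decomposition} says that this line is defined over $\Qb$ in Betti cohomology. This is a relation among linear periods.

\begin{cor}\label{periods}
Let $M_I$ be such a line. Let $\omega$ be a harmonic form in $M_I\otimes u$, where $u\in\pi_f^K$ is rational over $\Qb$. There is a complex number $p(\omega)$ such that
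$$\int_\gamma\omega\in p(\omega)\cdot\Qb$$
for every $D$-cycle $\gamma$ on $S$ with coefficients in $E^\vee$. Moreover $\int_S\omega\wedge\overline{\omega}\in|p(\omega)|^2\cdot\Qb$.
\end{cor}

\begin{proof}
Write the class of $\omega$ as $p(\omega)$ times an interior class defined over $\Qb$. For the last statement, we identify the complex conjugate of $E$ with $E^\vee$ by an invariant hermitian form defined over $\Qb$.
\end{proof}

The following lemma is standard (cf. \cite{Ser68}).

\begin{lem}\label{abelian}
Let $M$ be a direct sum of pure motives of rank one. Then its Mumford--Tate group is a torus. In every tensor construction on $M$ and $\Qb(1)$, the Tate classes are exactly the $\Qb_\ell$-linear combinations of Hodge classes.
\end{lem}

\begin{proof}
We may assume that $M$ contains $\Qb(1)$. Descend $M$ to a number field $k$ and to a number field of coefficients, and then regard it as a motive with rational coefficients. Its motivic Galois group is of multiplicative type. Let $\mu$ be the Hodge cocharacter. The Mumford--Tate group is the torus generated by the Galois conjugates of $\mu$.

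Since the motivic Galois group is commutative, its Betti and de Rham forms agree. The Hodge filtrations for the various embeddings of $k$ are therefore given by the conjugates of $\mu$. By the $\ell$-adic comparison theorem, so are the Hodge--Tate gradings at the places above $\ell$.

A tensor construction is a sum of characters of the motivic Galois group. By class field theory, a Hodge--Tate character has finite order exactly when all its Hodge--Tate weights vanish. So a character is trivial on an open subgroup of the Galois group if and only if it is trivial on the Mumford--Tate group.
\end{proof}

\begin{cor}\label{CM}
Let $\pi$ have regular weight, and suppose that its base change is a sum of Hecke characters. Then every non-zero $M_I$ is the complex realization of a motive of rank one. The Hodge structure of $M(\pi)$ is of CM type, and $M(\pi)$ satisfies the Mumford--Tate conjecture. The same holds for any finite direct sum of such motives, even for different $V$ and $F$.
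\end{cor}

\begin{proof}
A character is very regular. We apply Theorem \ref{decomposition}, formula (\ref{rank}) and Lemma \ref{abelian}.
\end{proof}

For example, let $F$ be cyclic over an imaginary quadratic field. Consider the automorphic induction of a very regular Hecke character $\chi$ of $F$, normalized as in \cite{Lin15a}. Its base change to $F$ is a sum of characters. So Corollaries \ref{periods} and \ref{CM} apply to all the descents of this base change to unitary groups $U(V)$ over $F^+$, in every signature and for every discrete series.

\subsection{Tate classes in general}

Let $\mathcal K$ be the set of $\bk$ with $M(\pi)_\bk\neq0$. The next hypothesis has two parts. The first is the prediction of \cite{Kot90}. The second holds, for instance, when the joint monodromy group of the $r_{i,v}$ contains $\prod_{i,v}SL_{n_i}$.

\begin{hyp}\label{galois}
On an open subgroup of the Galois group, the semisimplification of $M(\pi)_\ell$ is a twist of $\bigoplus_{\bk\in\mathcal K}r_\bk$ by a character. Each of these $r_\bk$ is irreducible on every open subgroup.
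\end{hyp}

\begin{cor}
Assume Hypothesis \ref{galois}.
\begin{enumerate}
\item The Galois representation $M(\pi)_\ell$ is semisimple.
\item Every Tate class in a Tate twist of $M(\pi)$ is a linear combination of Hodge classes.
\item Suppose moreover that the $r_\bk$ stay pairwise non-isomorphic on every open subgroup. Then every Tate class in $M(\pi)\otimes M(\pi)^\vee$ is a linear combination of motivated cycles.
\end{enumerate}
\end{cor}

\begin{proof}
On a small open subgroup, $M(\pi)_\ell$ has length $|\mathcal K|$. By Theorem \ref{decomposition} it is a direct sum of $|\mathcal K|$ non-zero subrepresentations. Each of them is therefore irreducible, which gives (1).

A Tate class has non-zero components only in summands of rank one, and Lemma \ref{abelian} gives (2). In case (3), Schur's lemma shows that the commutant is spanned by the projectors of Theorem \ref{decomposition}.
\end{proof}

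\subsection{Final remarks}

Theorem \ref{decomposition} falls short of the Tate conjecture in four respects.

\begin{enumerate}
\item The cycles are motivated. They are algebraic if the Lefschetz standard conjecture holds \cite{And96}, but we do not prove this.
\item The regularity assumptions are what make the residual representation cohomological. So the method says nothing about constant coefficients.
\item We do not identify $M(\pi)_\bk$ with a tensor product of exterior powers of motives coming from smaller unitary groups. Likewise, we do not identify the summands in Corollary \ref{CM} with the motives of Hecke characters.
\item A cuspidal automorphic induction has a single constituent, although its Galois representation splits over a finite extension. The theorem does not see that splitting on the original Shimura variety. It applies only after base change, as in the example above.
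\end{enumerate}

\begin{thebibliography}{KMSW}

\bibitem[And96]{And96} Y.~Andr\'e. Pour une th\'eorie inconditionnelle des motifs. \emph{Publ. Math. IH\'ES} 83, 1996.

\bibitem[Ara13]{Ara13} D.~Arapura. An abelian category of motivic sheaves. \emph{Adv. Math.} 233, 2013.

\bibitem[BG83]{BG83} A.~Borel and H.~Garland. Laplacian and the discrete spectrum of an arithmetic group. \emph{Amer. J. Math.} 105, 1983.

\bibitem[BR92]{BR92} D.~Blasius and J.~Rogawski. Tate classes and arithmetic quotients of the two-ball. In \emph{The zeta functions of Picard modular surfaces}. CRM, Montr\'eal, 1992.

\bibitem[BW00]{BW00} A.~Borel and N.~Wallach. \emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}. Second edition, AMS, 2000.

\bibitem[Car12]{Car12} A.~Caraiani. Local-global compatibility and the action of monodromy on nearby cycles. \emph{Duke Math. J.} 161, 2012.

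\bibitem[Che22]{Che22} S.-Y.~Chen. Algebraicity of ratios of Rankin--Selberg $L$-functions and applications to Deligne's conjecture. arXiv:2205.15382.

\bibitem[Clo90]{Clo90} L.~Clozel. Motifs et formes automorphes: applications du principe de fonctorialit\'e. In \emph{Automorphic forms, Shimura varieties, and $L$-functions I}. Academic Press, 1990.

\bibitem[Fra98]{Fra98} J.~Franke. Harmonic analysis in weighted $L_2$-spaces. \emph{Ann. Sci. \'ENS} 31, 1998.

\bibitem[FS98]{FS98} J.~Franke and J.~Schwermer. A decomposition of spaces of automorphic forms, and the Eisenstein cohomology of arithmetic groups. \emph{Math. Ann.} 311, 1998.

\bibitem[GHL25]{GHL25} H.~Grobner, M.~Harris and J.~Lin. Factorization of periods, construction of automorphic motives and Deligne's conjecture over CM-fields. arXiv:2509.02303.

\bibitem[Gro13]{Gro13} H.~Grobner. Residues of Eisenstein series and the automorphic cohomology of reductive groups. \emph{Compos. Math.} 149, 2013.

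\bibitem[Har97]{Har97} M.~Harris. $L$-functions and periods of polarized regular motives. \emph{J. Reine Angew. Math.} 483, 1997.

\bibitem[HM17]{HM17} A.~Huber and S.~M\"uller-Stach. \emph{Periods and Nori motives}. Springer, 2017.

\bibitem[IM24]{IM24} F.~Ivorra and S.~Morel. The four operations on perverse motives. \emph{J. Eur. Math. Soc.} 26, 2024.

\bibitem[IP23]{IP23} A.~Ichino and K.~Prasanna. Hodge classes and the Jacquet--Langlands correspondence. \emph{Forum Math. Pi} 11, 2023. arXiv:1806.10563.

\bibitem[JS81]{JS81} H.~Jacquet and J.~Shalika. On Euler products and the classification of automorphic forms, I and II. \emph{Amer. J. Math.} 103, 1981.

\bibitem[KMSW]{KMSW} T.~Kaletha, A.~M\'{\i}nguez, S.~W.~Shin and P.-J.~White. Endoscopic classification of representations: inner forms of unitary groups. arXiv:1409.3731.

\bibitem[Kot90]{Kot90} R.~Kottwitz. Shimura varieties and $\lambda$-adic representations. In \emph{Automorphic forms, Shimura varieties, and $L$-functions I}. Academic Press, 1990.

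\bibitem[KV95]{KV95} A.~Knapp and D.~Vogan. \emph{Cohomological induction and unitary representations}. Princeton University Press, 1995.

\bibitem[Lab11]{Lab11} J.-P.~Labesse. Changement de base CM et s\'eries discr\`etes. In \emph{On the stabilization of the trace formula}. International Press, 2011.

\bibitem[Lin15a]{Lin15a} J.~Lin. Period relations for automorphic induction and applications, I. arXiv preprint, November 2015.

\bibitem[Lin15b]{Lin15b} J.~Lin. Special values of automorphic $L$-functions for $GL_n\times GL_{n'}$ over CM fields, factorization and functoriality of arithmetic automorphic periods. arXiv:1511.03519.

\bibitem[LR91]{LR91} E.~Looijenga and M.~Rapoport. Weights in the local cohomology of a Baily--Borel compactification. \emph{Proc. Sympos. Pure Math.} 53, 1991.

\bibitem[Mok15]{Mok15} C.~P.~Mok. Endoscopic classification of representations of quasi-split unitary groups. \emph{Mem. Amer. Math. Soc.} 235, 2015.

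\bibitem[MR87]{MR87} V.~K.~Murty and D.~Ramakrishnan. Period relations and the Tate conjecture for Hilbert modular surfaces. \emph{Invent. Math.} 89, 1987.

\bibitem[MW95]{MW95} C.~M{\oe}glin and J.-L.~Waldspurger. \emph{Spectral decomposition and Eisenstein series}. Cambridge University Press, 1995.

\bibitem[NS16]{NS16} J.~Nekov\'a\v{r} and A.~Scholl. Introduction to plectic cohomology. \emph{Contemp. Math.} 664, 2016.

\bibitem[Pin90]{Pin90} R.~Pink. \emph{Arithmetical compactification of mixed Shimura varieties}. Bonner Math. Schriften 209, 1990.

\bibitem[Pin92]{Pin92} R.~Pink. On $\ell$-adic sheaves on Shimura varieties and their higher direct images in the Baily--Borel compactification. \emph{Math. Ann.} 292, 1992.

\bibitem[RS11]{RS11} J.~Rohlfs and B.~Speh. Pseudo Eisenstein forms and the cohomology of arithmetic groups III: residual cohomology classes. In \emph{On certain $L$-functions}. Clay Math. Proc. 13, 2011.

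\bibitem[RSZ20]{RSZ20} M.~Rapoport, B.~Smithling and W.~Zhang. Arithmetic diagonal cycles on unitary Shimura varieties. \emph{Compos. Math.} 156, 2020.

\bibitem[Sch83]{Sch83} J.~Schwermer. \emph{Kohomologie arithmetisch definierter Gruppen und Eisensteinreihen}. Lecture Notes in Math. 988, 1983.

\bibitem[Ser68]{Ser68} J.-P.~Serre. \emph{Abelian $\ell$-adic representations and elliptic curves}. Benjamin, 1968.

\bibitem[Sha81]{Sha81} F.~Shahidi. On certain $L$-functions. \emph{Amer. J. Math.} 103, 1981.

\bibitem[Swe22]{Swe22} N.~Sweeting. Tate classes and endoscopy for $\mathrm{GSp}_4$ over totally real fields. arXiv:2211.10838.

\bibitem[Ter24]{Ter24} L.~Terenzi. Tensor structure on perverse Nori motives. Preprint, 2024.

\bibitem[Tub23]{Tub23} S.~Tubach. On the Nori and Hodge realisations of Voevodsky motives. arXiv:2309.11999.

\bibitem[Ven01]{Ven01} T.~N.~Venkataramana. Cohomology of compact locally symmetric spaces. \emph{Compos. Math.} 125, 2001.

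\bibitem[VZ84]{VZ84} D.~Vogan and G.~Zuckerman. Unitary representations with non-zero cohomology. \emph{Compos. Math.} 53, 1984.

\bibitem[Wal84]{Wal84} N.~Wallach. On the constant term of a square integrable automorphic form. In \emph{Operator algebras and group representations II}. Pitman, 1984.

\end{thebibliography}

\end{document}
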